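# Spherical CR structures with prescribed holonomy on closed 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask which representations of the fundamental group of a closed oriented 3-manifold into $PU(2,1)$ are holonomies of spherical CR structures. For representations with dense image, a Stiefel–Whitney class turns out to be the only obstruction. The structures we build are unbranched and live on the given manifold. In particular the connected sum of the Poincaré sphere with its mirror image is spherical, contrary to two conjectures of J.-H. Cheng.

## 1. Introduction

This paper concerns the existence of spherical CR structures on closed 3-manifolds. Let $G=PU(2,1)$ be the group of CR automorphisms of $S^3\subset\mathbb C^2$. A spherical CR structure on $M$ is given by a holonomy representation $\rho:\pi_1M\to G$ and a $\rho$-equivariant local diffeomorphism from the universal cover of $M$ to $S^3$.

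Cheng and Tsai [CT] determined the deformations of the circle-invariant structures on a circle bundle over a surface of genus $g>1$. These form a manifold of dimension $8g-6$, diffeomorphic to the unramified universal Picard variety, and their holonomies all preserve a complex line. Behind their work lies the general question of which manifolds and which representations occur at all.

There is one evident obstruction. A representation $\rho$ defines a flat $S^3$-bundle over $M$. Let $w_2(\rho)\in H^2(M;\mathbb Z/2)$ be the second Stiefel–Whitney class of its vertical tangent bundle, pulled back by any section. If $\rho$ is a holonomy, this pullback is $TM$, so $w_2(\rho)=0$.

**Theorem A.** *Let $M$ be a closed connected oriented 3-manifold, and let $\rho:\pi_1M\to G$ have dense image. Then $\rho$ is the holonomy of a spherical CR structure on $M$ inducing the given orientation if and only if $w_2(\rho)=0$.*

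A Zariski dense subgroup of $G$ is either dense or discrete. So Theorem A decides the question for every Zariski dense representation with nondiscrete image.

**Corollary B.** *(1) Every closed oriented 3-manifold whose fundamental group maps onto the free group of rank two has a spherical CR structure.*

*(2) Let $M$ be an oriented circle bundle of Euler number $e$ over a closed oriented surface of genus $>1$. A dense representation of the surface group is a holonomy on $M$ if and only if $e$ is odd or its flat $G$-bundle has even degree.*

*(3) If $P$ is the Poincaré homology sphere, then $P\#\bar P$ has a spherical CR structure. Its contact structure is overtwisted.*

Cheng [Ch] conjectured that closed spherical CR 3-manifolds are tight, and that $P\#\bar P$ has no spherical structure. Part (3) disproves both statements.

Goldman [Go1] showed that closed Euclidean and Sol manifolds have no spherical CR structure. Existence results have come mainly from discrete groups and their deformations; see [BS], [GKL], [AG], [Sc], [DF] and, for recent work, [MX]. For some further representations, branched structures were built in [FW] and [Ca]. The closest precedent for Theorem A is the theorem of Gallo, Kapovich and Marden [GKM], although the proofs are different:

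| | surfaces of genus $>1$ | 3-manifolds |
|---|---|---|
| geometry | $(PSL(2,\mathbb C),\mathbb CP^1)$ | $(PU(2,1),S^3)$ |
| hypothesis on $\rho$ | nonelementary | dense |
| obstruction | lifting to $SL(2,\mathbb C)$ | $w_2(\rho)$ |

Our plan is to construct a developing map with folds, which reverses orientation exactly on a product region $N\cong\Sigma\times[0,1]$ in $M$. We arrange that $N$ also embeds in a closed spherical CR manifold $\Sigma\times S^1$. Replacing $N$ by its complement there removes the folds without changing $M$ or $\rho$. Replacing a reversed region by its complement is Alexander's trick [Al], and the insertion resembles grafting [Go3].

The difficulty is that $\Sigma\times S^1$ must be chosen before the folded map. We overcome it by assembling $N$ from a finite list of pieces. The following result supplies a manifold containing them all; formal structures are defined in section 2.

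**Theorem C.** *Let $H$ be a ball with $r$ one-handles, carrying a spherical CR structure. There are a compact orientable surface $F$ with connected boundary, and a spherical CR structure on $X=\Sigma\times S^1$, where $\Sigma=\partial(F\times[0,1])$, such that:*

*(1) the flat bundle of $X$ is pulled back from $F$;*

*(2) $X$ contains disjoint copies $H^+,H^-$ of $H$, and the loop through the $i$-th handle of $H^\pm$ has degree $\pm1$ over $S^1$ and projects to $a_i$, where $a_1,\dots,a_r$ is part of a free basis of $\pi_1F$;*

*(3) the formal structure along $\Sigma\times\{\mathrm{pt}\}$ extends over $F\times[0,1]$.*

Section 2 collects what we need from the theory of folds [El] and wrinkles [EM]. In section 3 we reduce all defects of a developing map to copies of one model. Section 4 proves Theorem C, using a variant of the necklace construction of [GLT]. Section 5 proves Theorem A and Corollary B. Appendix A joins branch curves by Montesinos' move [Mo], in the spirit of [HMT].

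Two problems remain. Our method says nothing about discrete holonomy, and it does not control the contact structure.

## 2. Sections of flat bundles

Let $W$ be an oriented 3-manifold with a flat $G$-bundle, and let $E$ be the associated $S^3$-bundle. In a flat local trivialization a section of $E$ is a map to $S^3$, its *development*. The section is *regular* where its development is an orientation-preserving local diffeomorphism. An everywhere regular section is a spherical CR structure with the given holonomy. Cutting and pasting will sometimes produce piecewise smooth local homeomorphisms. We treat these as regular, since smoothings of 3-manifolds are unique.

Regularity is an open condition on the connection and the 1-jet of the section. This has two standard consequences, which we call *stability*. On a compact manifold, every representation near a holonomy is the holonomy of a nearby structure. If the holonomy near a compact set $K$ in the interior is unchanged, the new structure contains a copy of $K$ close to $K$.

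A *formal structure* is a section $\sigma$ of $E$ together with an orientation-preserving isomorphism from $TW$ to the vertical tangent bundle along $\sigma$. Formal structures are sections of a bundle with fibre homotopy equivalent to $S^3\times SO(3)$, which has $\pi_1=\mathbb Z/2$ and $\pi_2=0$. We use the following facts.

- A formal structure exists if and only if $w_2(\rho)=0$, because $W$ is parallelizable.
- Over a surface or a handlebody, two formal structures are homotopic if and only if their difference class in $H^1(\,\cdot\,;\mathbb Z/2)$ vanishes.
- A section along a surface whose development is an immersion determines a formal structure along that surface, up to homotopy.
- Twisting an embedded handlebody once along a meridian disc changes its induced formal structure by the dual class. So twisting handles realizes any formal structure on it.

A map of 3-manifolds is *folded along* a surface $S$ if it is a local diffeomorphism off $S$, and has the local form $(x,y,z)\mapsto(x,y,z^2)$ along $S=\{z=0\}$.

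**Theorem 2.1** (Eliashberg [El, Theorem 2.2]; see also [Gr, 2.1.3]). *Let a properly embedded surface $S$ divide a 3-ball $C$ into parts $C_+$ and $C_-$. Let $K\supset\partial C$ be a subcomplex whose complement is an open 3-cell meeting $S$. Consider a map from a neighborhood of $K$ to $S^3$ which is folded along $S$, preserves orientation on $C_+$ and reverses it on $C_-$. Then it agrees near $K$ with such a map defined on all of $C$.*

The general theorem assumes a formal extension. Here one exists because $\pi_2(S^3\times SO(3))=0$.

A section has *branching of order $k$* along a link if its development is locally equivalent there to $(s,w)\mapsto(s,w^k)$, $w\in\mathbb C$.

**Lemma 2.2.** *Let $W$ be compact and connected, with a formal structure that comes from a regular section near $\partial W\neq\emptyset$. That section extends to one which is regular except for branching of order two along a link whose components bound disjoint embedded discs. It also extends to one which is regular except for branching of order three along a link.*

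*Proof.* Build $W$ from its boundary by attaching handles. The flat bundle is trivial over each handle. The Smale–Hirsch theorem makes the formal structure regular near the handles of index at most two.

On the 3-handles we use the wrinkling theorem [EM]. It states that a formal immersion between manifolds of equal dimension, genuine near a closed set, can be replaced relative to that set by a map that is an immersion outside finitely many disjoint wrinkles. A wrinkle is equivalent to
$$(y,z)\longmapsto\big(y,\ z^3+3(|y|^2-1)z\big)$$
on a neighborhood of the unit ball of $\mathbb R^2\times\mathbb R$.

The unit ball is mapped homeomorphically, reversing orientation, onto a lens in $S^3$. Remove it and glue in the closure of the complement of the lens, which is again a ball. The manifold and the flat bundle are unchanged. The new section is regular across the two open hemispheres, and it has branching of order two along the equator. The equator bounds a hemisphere, which develops injectively. This proves the first statement.

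For the second, cut $W$ along that hemisphere, cut $S^3$ along its image, and glue crosswise. This inserts another ball and raises the order to three. ∎

The next lemma is proved in Appendix A.

**Lemma 2.3.** *Let $W$ be connected. Suppose a section is regular except for branching of order two along $L\cup L_1\cup\dots\cup L_p$, where $L$ is a knot and the $L_i$ bound disjoint embedded discs missing $L$. Then it can be changed in the interior of $W$ so that its only singularity is branching of order two along a knot isotopic to $L$.*

## 3. Thin tubes and standard holes

Identify $S^3$ minus a point with the Heisenberg group, with coordinates $(x+iy,t)$. Let $Z\in\mathfrak g$ generate the translations along the $x$-axis, and put $u=\exp Z$. Identify the plane $\Pi=\{x=0\}$ with $\mathbb C$, so that $(s,w)\mapsto\exp(sZ)w$ is an orientation-preserving identification of $\mathbb R\times\Pi$ with the Heisenberg group. Let $D_R\subset\Pi$ be the closed disc of radius $R$ about $0$. The dilation $\delta_r$ maps $D_R$ into itself for $r\le1$.

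A *tube* in $W$ is an embedded $I\times D_R$, where $I=[0,m]$ or $\mathbb R/m\mathbb Z$ with $m$ an integer, together with a trivialization of the flat bundle in which sections develop as
$$(s,w)\longmapsto f(s)\,\sigma(s,w),\qquad f(s)\in G .$$
We call $f$ the *frame*, $f^{-1}f'$ the *speed*, and $[j,j+1]\times D_R$ a *block*. A tube or block is *plain* if $\sigma$ equals $\sigma_0(s,w)=w$. A plain tube with speed near $Z$ is regular.

**Lemma 3.1.** *Fix $R,\varepsilon>0$, and let $W$ carry a spherical CR structure.*

*(a) Every Legendrian knot is the core of an arbitrarily thin plain tube with cross-section $D_R$ and speed within $\varepsilon$ of $Z$. The longitudes $w=\mathrm{const}$ give the contact framing.*

*(b) There is an integer $\ell=\ell(R,\varepsilon)$ with the following property. Let $T_1,T_2$ be disjoint plain tubes $[0,\ell]\times D_R$ of speed $Z$. Let $k$ be an embedded Legendrian arc outside them, continuing the core of $T_1$ smoothly into that of $T_2$. Then some plain tube with speed within $\varepsilon$ of $Z$ begins with the first block of $T_1$ and ends with the last block of $T_2$. It lies in the union of $T_1$, $T_2$ and an arbitrarily small neighborhood of $k$.*

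*Proof.* Parametrize the Legendrian curve by $v$. The stabilizer of $0$ in $G$ acts transitively on nonzero contact vectors at $0$, with connected isotropy groups. So we can choose frames $\varphi(v)$ with $\varphi(v)0$ on the developed curve and
$$\varphi^{-1}\varphi'=Z+p(v),$$
where $p(v)$ lies in the Lie algebra of that stabilizer. In (b) we use the given frames on $T_1$ and $T_2$, so $p=0$ there.

For a function $0<r(v)\le1$ put $f=\varphi\,\delta_{r}$ and $ds=dv/r$. We have $\operatorname{Ad}(\delta_r^{-1})Z=Z/r$, while $\operatorname{Ad}(\delta_r^{-1})p$ stays bounded. Hence
$$f^{-1}\frac{df}{ds}=Z+O(r|p|)+O\Big(\Big|\frac{dr}{dv}\Big|\Big).$$
The map $(v,w)\mapsto\varphi(v)w$ defines an embedding in $W$ near $w=0$, and on all of $T_1\cup T_2$.

For (a), take $r$ to be a small constant. For (b), let $r$ fall slowly from $1$ to a small constant inside $T_1$ and rise again inside $T_2$. The length needed for this depends only on $\varepsilon$. Varying the small constant makes the total $s$-length an integer. ∎

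Fix a function $\chi:[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$. For $g$ near $u$ put
$$f_g(s)=\exp\big(\chi(s)\log(gu^{-1})\big)\exp(sZ).$$
This path runs from $1$ to $g$, and its speed is $Z$ near both ends.

**Lemma 3.2.** *Consider a tube with cross-section $D_{2R}$, frame $f$ and section $\sigma$. Given $h_j\in G$ for integers $j$ (equivariantly if $I$ is a circle), put $g_j=h_j^{-1}h_{j+1}$ and $h(j+s)=h_jf_{g_j}(s)$. Suppose that on each block the speed is close to $Z$ and $f(j)^{-1}h_j$ is close to $1$ at both ends. Then the section can be changed, away from the lateral boundary, so that on $I\times D_R$ it is given by $\sigma$ in the frame $h$. On a block where these two errors are at most $\varepsilon$ and $\eta$, the change is $O(\varepsilon+\eta)$ in $C^1$.*

*Proof.* On such a block $f^{-1}h$ is within $O(\varepsilon+\eta)$ of $1$ in $C^1$. Replace $\sigma$ by $\exp\big(\psi(w)\log(f^{-1}h)\big)\sigma$, where $\psi=1$ on $D_R$ and $\psi=0$ near $\partial D_{2R}$. ∎

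**Proposition 3.3.** *There is an immersion $\tau:S^2\times[0,1]\to S^3$ with the following property. Under the hypotheses of Lemma 2.2, the section extends to one that is regular outside finitely many disjoint balls, and the balls have disjoint outer collars on which the development is $\tau$, up to $G$.*

We call these balls *standard holes*.

*Proof.* Consider the section $(s,w)\mapsto w^3$ on $\mathbb R\times D_1$, with speed $Z$. Along the circle $\{0\}\times\partial D_1$ its derivative makes two full turns, so it is null-homotopic in $SO(3)$. By the Smale–Hirsch theorem there is a section $\sigma_*$, periodic in $s$, which equals $w^3$ near the lateral boundary and is regular near the discs $\{j\}\times D_1$. It is regular outside one ball in each block. Let $\tau$ be its development on a collar of that ball.

Now use Lemma 2.2 with branching of order three. A neighborhood of a branch curve is a cyclic branched cover of a solid torus with a spherical CR structure. Move the branch curve in that solid torus to a nearby Legendrian knot. Stabilization changes the contact framing by one, so we may assume that the cover is trivial along the contact longitude.

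By Lemma 3.1(a), the branch curve is then the core of a tube with section $w^3$ and speed as close to $Z$ as we wish. Replace $w^3$ by $\sigma_*$. By stability each block contains an exact copy of the collar $\tau$, and the section is regular outside the balls enclosed by these collars. ∎

## 4. Circle bundles containing a given handlebody: Proof of Theorem C

We use two classical families of spherical CR circle bundles over a closed hyperbolic surface of genus $\gamma$; see [BS], [GKL].

- The complement of the circle $\{z_2=0\}$ in $S^3$ fibres over the unit disc, equivariantly under $SU(1,1)$. The quotients by surface groups are the *$\mathbb C$-Fuchsian* bundles. They have Euler number $1-\gamma$.
- The complement of the circle of real points is equivariantly the unit tangent bundle of the real hyperbolic plane, under $SO_0(2,1)$. The quotients are the *$\mathbb R$-Fuchsian* bundles. They have Euler number $2\gamma-2$.

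In both cases the fibres have trivial holonomy. We also use an elementary fact.

**(4.1)** Consider a circle bundle over a compact orientable surface with connected boundary. Of the two fibrewise double covers of its boundary torus, exactly one extends over the bundle, namely the one that is trivial over the boundary of a section.

**Lemma 4.1.** *Let a section have branching of order two along a knot $L$. After a change near $L$, a solid torus with core isotopic to $L$ can be replaced by an unbranched spherical CR circle bundle over a compact orientable surface with connected boundary. Its fibres are the meridians of $L$ and have trivial holonomy. This bundle can be varied, keeping its boundary, so as to raise the Euler number by any positive integer.*

*Proof.* Take the circle of real points to be the $x$-axis together with $\infty$. Let $F_0$ be a hyperbolic surface of genus one bounded by a horocycle $c$ and a geodesic $c'$, and let $Y_0$ be the $\mathbb R$-Fuchsian bundle over it. Normalize the holonomy of $c$ to be $u$.

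Translations along the $x$-axis and dilations generate a group acting simply transitively on the hyperbolic plane. Hence the torus over $c$ develops onto $\mathbb R\times\beta$, where $\beta\subset\Pi$ is a simple closed curve around $0$, and $Y_0$ lies on its inner side. After an isotopy of the projection, the fibres over $c$ are the curves $\{s\}\times\beta$. Trivialize the flat bundle over $F_0$ so that its connection form $\alpha$ is $Z\,ds$ along $c=\mathbb R/\mathbb Z$. Choose $R$ with $\beta\subset\operatorname{int}D_R$.

Cut $F_0$ along an arc from $c$ to $c'$, obtaining a one-holed torus $F_1$. Its holonomy is Zariski dense in $SO_0(2,1)$, so it fixes no nonzero vector of $\mathfrak g$. The commutator map $G\times G\to G$ is a submersion at such a pair [Go2]. So every small change of the boundary holonomy of $F_1$ is realized by a small change of the flat connection.

After a small gauge transformation we obtain flat connections $\alpha_g$ on $F_1$, for $g$ near $u$, tending to $\alpha$ as $g\to u$. They equal $f_g^{-1}df_g$ along $c$, and $\alpha$ near the rest of $\partial F_1$. For $g$ close to $u$, the section of $Y_0$ over $F_1$ is still regular for $\alpha_g$.

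A neighborhood of $L$ is a branched double cover of a solid torus with a spherical CR structure. Choose a Legendrian approximation of the core, stabilized so that the cover is nontrivial along the contact longitude. By Lemmas 3.1(a) and 3.2, we may assume that the cover is branched along the core of a plain tube $\mathbb R/m\mathbb Z\times D_R$ whose frames on the blocks are $h_jf_{g_j}$, with all $g_j$ close to $u$.

Glue $m$ copies of $F_1$ cyclically, with the connections $\alpha_{g_j}$. The copies of $c'$ form one closed geodesic. Cap it with a hyperbolic surface of genus $n\ge1$ and its $\mathbb R$-Fuchsian bundle. We obtain a spherical CR circle bundle over a surface $F'$ with connected boundary. Its boundary is exactly the torus $\mathbb R/m\mathbb Z\times\beta$ of the plain tube, and it lies on the inner side.

Topologically this is the unit tangent bundle of $F'$, and the longitudes correspond to the tangent field of $\partial F'$. Since $\chi(F')$ is odd, (4.1) shows that our double cover of the torus extends. The extension is the required bundle. Raising $n$ by one raises the Euler number by two before taking the double cover, and so by one afterwards. ∎

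**Proof of Theorem C.** Let $Q$ be the connected sum of $\mathbb RP^2$ with an orientable surface of genus $r$ having two boundary circles. Let $Y\to Q$ be the circle bundle with orientable total space, and let $a_i,b_i$ be standard generators of the orientable summand. Define a flat $G$-bundle on $Q$ by sending $a_i$ to the holonomy of the $i$-th handle of $H$. The $b_i$, the boundary circles and the core of the Möbius band are sent to $1$. Pull this bundle back to $Y$.

The bundle $TY$ is pulled back from an orientable, hence trivial, bundle over $Q$. So $Y$ has a formal structure pulled back from $Q$. Embed $H$ in $Y$, away from the Möbius band, with its handles running over the $a_i$. Twist the handles so that the formal structures agree.

Let $\Delta$ be a disc about $0$ in the unit disc, small enough to embed in closed hyperbolic surfaces of every genus. Let $T\subset S^3$ be the complement of the part lying over $\operatorname{int}\Delta$. It is a solid torus around $\{z_2=0\}$ whose meridians are fibres. It has two double covers branched along its core, modelled on
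$$(s,w)\mapsto(s,e^{2\pi ijs}w^2),\qquad s\in\mathbb R/\mathbb Z,\quad j=0,1.$$
Along a meridian both are formally homotopic to a rotation-invariant structure, since two full turns are trivial in $\pi_1SO(3)$. Along a longitude they differ. So each boundary torus of $Y$ can be filled by one of these covers, with the fibre as meridian, compatibly with the formal structure. Call the two branch curves $L$ and $L'$.

Apply Lemma 2.2 to the complement of $H$ in $Y$. Then use Lemma 2.3, away from $H$ and from the solid torus around $L'$, to merge all new branch curves into $L$. The result is branched along $L'$ and along a knot isotopic to $L$.

Replace the solid torus around the latter as in Lemma 4.1. Replace the one around $L'$ by a fibrewise double cover of a $\mathbb C$-Fuchsian bundle over a closed surface of genus $\gamma$ minus $\Delta$. By (4.1) this is possible for all $\gamma$ of one parity.

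We now have a closed, unbranched spherical CR manifold $X_1\supset H$. It is a circle bundle over $B=F\cup(\text{Möbius band})$, where $F$ is orientable with connected boundary. The fibres and the Möbius band have trivial holonomy. Raising $\gamma$ by two lowers the Euler number by one, while Lemma 4.1 lets us raise it. So we may assume that the Euler number is zero and $X_1\to B$ has a section. Changing the section over $F$ by a class in $H^1(F,\partial F;\mathbb Z)$, we arrange that each handle of $H$ winds exactly once around the fibre relative to it.

The orientation cover of $B$ consists of two copies $F_\pm$ of $F$ joined by an annulus. We identify it with $\Sigma=\partial(F\times[0,1])$. Let $X$ be the pullback of $X_1$ to $\Sigma$. The section lifts and gives $X=\Sigma\times S^1$. Assertion (1) holds because the fibres and the Möbius band have trivial holonomy. The deck transformation reverses the fibres, which gives (2).

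For (3), the section over $F$ is an immersed surface in $X_1$, so it determines a formal structure on $F\times[0,1]$. This agrees with the formal structure along $\Sigma$ on both $F_+$ and $F_-$. Since $H_1(F_+)\oplus H_1(F_-)$ maps onto $H_1(\Sigma)$, the difference class vanishes. ∎

## 5. Removing the folds: Proof of Theorem A and Corollary B

**Proof of Theorem A.** Necessity was noted in section 1. Assume that $\rho$ has dense image and $w_2(\rho)=0$.

*Step 1. Two kinds of blocks.* Fix $\varepsilon$ so small that Lemma 3.2, with errors at most $\varepsilon$, keeps plain blocks of cross-section $D_2$ regular. Let $\ell=\ell(2,\varepsilon)$.

Inside the collar $\tau$ choose a plain tube of speed $Z$ and length $2\ell+1$; a sufficiently small dilate fits. Join its middle block to the inner boundary of the collar by an arc. For any standard hole, the middle block, a neighborhood of the arc and a neighborhood of the hole together form a ball. Parametrize this ball as $[0,1]\times D_2$, making no change near the two ends.

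We call it a *hole block*. Its speed is $Z$. Outside a compact subset of $(0,1)\times\operatorname{int}D_{1/2}$ its section is a fixed regular section $\sigma_1$, equal to $\sigma_0$ near the ends.

Choose $\eta\le\varepsilon$ so small that Lemma 3.2, applied with speed exactly $Z$, keeps $\sigma_1$ regular on $|w|\ge\frac12$. By density, choose a finite set $\mathcal G\subset\rho(\pi_1M)$ which is $\eta$-dense, for a left-invariant metric, in the neighborhood of $u$ where $f_g$ is defined.

*Step 2. A finite list of folded blocks.* We first fix a germ $\kappa$ along $\{0\}\times D_2$ of a map from $\mathbb R\times\Pi$ to itself, commuting with rotations of $\Pi$. It is the identity for $|w|\ge\frac12$ and is folded along $|w|=\frac14$. On $|w|\le\frac14$ it is injective, sends $s$ to $-s$, and is increasing in $|w|$. Between the radii $\frac14$ and $\frac12$ its profile curve makes a U-turn away from the axis.

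Put $D'=D_{1/4}$ and $d=\kappa(\{0\}\times D')\subset\Pi$. Let the *hub* $\mathcal B$ be a round ball in $\mathbb R\times\Pi$, centered at $0$ and containing $d$ in its interior. Call $\{s\le0\}$ its outgoing half and $\{s\ge0\}$ its incoming half.

A *letter* is an element $g\in\mathcal G$ together with a type: plain, hole or last. For each letter we prescribe a map to $S^3$ near the boundary of $C=[0,1]\times D_1$.

- Near the lateral boundary it is $f_g\sigma_1$ for the hole type, and $f_g\sigma_0$ otherwise. We discard the letters for which this is not regular.
- Near $s=0$ it is $\kappa$.
- Near $s=1$ it is $g\,\kappa(s-1,w)$, except for the last type, where it is $f_g\sigma_0$.

The negative part $C_-$ is $[0,1]\times D'$. For the last type it is $[0,\frac12]\times D'$ with its far end rounded.

We prescribe the map on the ends of $C_-$ as well. The piece $[0,\frac14]\times D'$ is mapped homeomorphically, with a fold along its side, onto a solid cylinder in the outgoing half of $\mathcal B$. This cylinder runs from $d$ transversally to a small disc in $\partial\mathcal B$, and meets $\Pi$ only in $d$. Except for the last type, $[\frac34,1]\times D'$ is mapped in the same way into the incoming half of $g\mathcal B$. We choose all the resulting small discs in $\partial\mathcal B$ pairwise disjoint.

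By Theorem 2.1 each of these maps extends over $C$, folded along the frontier of $C_-$. Fix one extension for each letter.

Attach the remaining part of each $C_-$ to $\mathcal B$ along its small discs. A letter of the last type contributes a ball attached along one disc. Every other letter contributes a one-handle with holonomy $g$. The fixed maps give the resulting handlebody $H$ a spherical CR structure.

*Step 3. A reversed layer in $M$.* Apply Theorem C to $H$. The holonomies of the $a_i$ lie in $\rho(\pi_1M)$. By density there is a homomorphism $\iota:\pi_1F\to\pi_1M$ such that $\rho\iota$ equals the holonomy of $X$ on the $a_i$, and is as close to it as we wish on the other free generators. By stability we may assume that $X$ has holonomy $\rho\iota$ and still satisfies (1)–(3).

Embed the handlebody $V=F\times[0,1]$ in $M$ so as to induce $\iota$. Since $w_2(\rho)=0$, there is a formal structure on $M$. By (3), after twisting the handles of $V$, it agrees along $\Sigma=\partial V$ with the one coming from $X$.

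Let $\widetilde X=\Sigma\times\mathbb R$. The preimage of $H^+$ contains hubs $\mathcal B_j$, $j\in\mathbb Z$, and every lifted handle runs from some $\mathcal B_j$ up to $\mathcal B_{j+1}$. Number them so that the part from $\mathcal B_0$ onward lies above $\Sigma\times[-1,1]$. In the same way we get a sequence of hubs over $H^-$ running downward, below $\Sigma\times[-1,1]$.

Let $N_0\subset\widetilde X$ be the union of $\Sigma\times[-1,1]$ and two fingers, one on each side. Each finger passes through the incoming half of the initial hub and ends on its disc $d$, where it has the form given by $\kappa$ for $s\le0$. Otherwise the fingers avoid the two sequences of hubs and the pieces attached to their outgoing halves.

Embed $N_0$ in $M$, reversing orientation, as a collar of $\Sigma$ with two fingers. Give it the section coming from $\widetilde X$, extended with a fold along its boundary. At the tip of each finger attach a tube $[0,\ell+1]\times D_2$ of speed $Z$, meeting $N_0$ in $\{0\}\times D'$. Its frame at $s=0$ is that of the initial hub. Prescribe the development to be $\kappa$ near $s=0$, and the section to be $\sigma_0$ where $|w|\ge\frac12$ or $s\ge\frac12$.

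The complement of $N_0$ and these two tubes has two components. Up to a small push of the boundary off the fold, each carries a regular section near its boundary. That boundary is a copy of $\Sigma$ modified over a disc, so the section extends formally by our choice of $V$. By Proposition 3.3 it extends regularly outside finitely many standard holes.

*Step 4. Threading the holes.* Work in one of the two components. By Step 1, each hole lies in a hole block, with plain tubes of length $\ell$ on either side of it. Lemma 3.1(b), applied along disjoint Legendrian arcs, joins the tube at the finger and all these tubes in series.

We get one embedded tube that starts at the finger and contains all the holes of the component. Apart from the prescribed first block, each of its blocks is either a hole block, or plain with speed within $\varepsilon$ of $Z$. We may assume that the final two blocks are plain.

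Let $f$ be its frame and put $h_0=f(0)$. Inductively choose $g_j\in\mathcal G$ within $\eta$ of $h_j^{-1}f(j+1)$, and put $h_{j+1}=h_jg_j$. Then $f(j)^{-1}h_j$ is within $\eta$ of $1$ for all $j$.

Apply Lemma 3.2, cutting the change off in the final block. There is no change near $s=0$. By the choice of $\varepsilon$ and $\eta$, the section remains regular on $|w|\ge\frac12$ and on the final block. Near the lateral boundary of each earlier block $[j,j+1]\times D_1$, its development is now $h_jf_{g_j}\sigma_0$ or $h_jf_{g_j}\sigma_1$.

Inside that block, replace the development by $h_j$ times the map of the corresponding letter. Use the last type for the block preceding the final one. These maps fit together, because consecutive ones both equal $h_{j+1}\kappa$ near their common end. Do the same in the other component.

We obtain a section over all of $M$. It is regular outside a region $N$ and folded along $\partial N$. The region $N$ is the union of $N_0$ and two chains of negative parts $C_-$.

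The embedding of $N_0$ in $\widetilde X$ extends to $N$, compatibly with the developments. To see this, send the $j$-th negative part of the upper chain through the outgoing half of $\mathcal B_j$, along the handle of its letter, and through the incoming half of $\mathcal B_{j+1}$ to the disc $d$. The final negative part ends in the ball belonging to its letter. Each hub is visited once, so this map is injective. Treat the lower chain in the same way.

In both $M$ and $\widetilde X$, the region $N$ is a product layer with two balls attached along discs.

*Step 5. Passing to the complement.* For large $k$, the region $N$ embeds in the cyclic cover $X_k=\Sigma\times\mathbb R/k\mathbb Z$, and it is isotopic there to $\Sigma\times[0,k/2]$. Put
$$M'=(M\setminus\operatorname{int}N)\ \cup_{\partial N}\ (X_k\setminus\operatorname{int}N).$$
Along the fold, $M\setminus N$ develops to the same side as $N$, while $X_k\setminus N$ develops to the opposite side. So the glued section is regular everywhere, and $M'$ is a spherical CR manifold.

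The flat bundle of $X_k$ is pulled back from $\Sigma$. Hence the reflection of the circle, conjugated by the isotopy above, identifies $X_k\setminus\operatorname{int}N$ with $N$. This identification preserves the flat bundles and is the identity over $\partial N$. It identifies $M'$ with $M$, with holonomy $\rho$ and the given orientation. ∎

**Proof of Corollary B.** (1) The group $G$ has a dense subgroup with two generators [Ku]. A representation factoring through a free group has $w_2=0$, since its flat bundle is pulled back from a graph.

(2) The group $G$ retracts onto $U(2)$, and the vertical tangent bundle of the sphere bundle is the sum of a trivial line and the determinant bundle. So $w_2(\rho)$ is the pullback to $M$ of the degree modulo two. By the Gysin sequence this vanishes exactly when the degree is even or $e$ is odd.

(3) Here $H^2(P\#\bar P;\mathbb Z/2)=0$, and the fundamental group is $I^**I^*$, where $I^*\subset SU(2)\subset G$ is the binary icosahedral group. The group $I^*$ acts freely on $S^3$ and fixes only the origin of the ball. Choose $h\in G$ moving the origin by a small nonzero distance, and let $\Gamma$ be generated by $I^*$ and $hI^*h^{-1}$.

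If $\Gamma$ were discrete, it would be virtually nilpotent by the Margulis lemma. It would then fix a point of the ball or preserve a set of one or two points of $S^3$. Neither is possible. So the Lie algebra $\mathfrak h$ of the closure of $\Gamma$ is nonzero.

Under $I^*$ we have $\mathfrak g=\mathbb R\oplus\mathfrak{su}(2)\oplus\mathbb C^2$, a sum of inequivalent irreducible modules, and $\mathbb C^2$ generates $\mathfrak g$. If $\mathfrak h\ne\mathfrak g$, then $\mathfrak h$ is a nonzero sum of the first two summands, and the origin is its only fixed point in the ball. The same argument applies to $hI^*h^{-1}$ and $h(0)$, a contradiction. Thus $\Gamma$ is dense, and Theorem A applies.

Finally, $P\#\bar P$ has no tight contact structure [EH]. ∎

## Appendix A: Joining branch curves

We prove Lemma 2.3. It suffices to remove $L_p$ while keeping the other hypotheses.

Choose an arc from $L$ to $L_p$ which otherwise misses the link and the discs. After a small perturbation it develops injectively. Thicken it to a narrow rectangle $R$, also developing injectively, whose short sides run parallel and very close to $L$ and $L_p$. Cut $W$ along $R$, cut $S^3$ along the image of $R$, and glue crosswise. This inserts a ball, so the manifold and the flat bundle are unchanged. There is one new branch circle $\partial R$ of order two, and it bounds a disc disjoint from the others.

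Near a short side of $R$, take a small box $[0,1]\times D$ in $S^3$ which meets the images of the two neighboring branch curves in parallel segments. The local component of its preimage containing these curves has three sheets: two at the old branch curve and one in the inserted sphere. It is the product of $[0,1]$ with the connected three-sheeted cover of a disc having two simple branch points. So it is equivalent to
$$(s,w)\longmapsto(s,\ w^3-3w).$$

Replace this map by
$$(s,w)\longmapsto\big(s,\ w^3-3e^{2\pi i\chi(s)}w\big).$$
For large $|w|$ both polynomials are cubes of coordinates close to $w$. Hence the change can be cut off near the lateral boundary without creating critical points. This is Montesinos' move. It preserves the manifold and the flat bundle, and it replaces the two branch arcs $w=\pm1$ by $w=\pm e^{\pi i\chi(s)}$. In other words it inserts a half twist between them.

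Perform the move at both ends of $R$. This joins $L$, $\partial R$ and $L_p$ into one knot. The circles $\partial R$ and $L_p$ bound disjoint discs, and in each box the strip between the two arcs can be taken to miss the interiors of those discs. So both half twists are undone by turning the discs over, and the new knot is isotopic to $L$. The discs bounded by $L_1,\dots,L_{p-1}$ are untouched. ∎
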